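\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\nd}{\nabla}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\IT}[1]{{\rm(}{\it #1}\/{\rm)}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\qquad$\square$\vspace{0.2cm}}
\newcommand{\step}[2]{\vspace{0.2cm}\noindent{\em Step #1: #2.} }

\begin{document}
\title{Prescribing Pontrjagin forms at the sharp H\"older exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Pontrjagin forms of a metric depend only on its conformal class.
We consider Yau's question of which closed forms occur in this way.
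On a closed manifold of any dimension, choose one closed form in each
Pontrjagin class. We show that these are simultaneously the Pontrjagin
forms of a metric that is of class $C^{1,\alpha}$ for every $\alpha<1$.
At this regularity the forms are canonically defined as currents, and
we determine exactly which currents arise. The Chern--Simons
transgressions can also be prescribed, modulo exact forms. The exponent
is optimal: in dimensions at least $14$, generic smooth data are not
realised by any $C^{1,1}$ metric. The proof is a convex integration for
a system in which the number of equations is exponential in the
dimension and the number of unknowns is quadratic.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview}
The Pontrjagin forms of a Riemannian or pseudo-Riemannian metric are
conformally invariant \cite{Avez,CS}. Branson and Gover \cite{BG}
explained this by identifying them with the characteristic forms of the
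tractor connection. They then used these forms, together with their
$Q$-operators, to build global conformal invariants and to pose
prescription problems. Behind such constructions lies a more basic
prescription problem, which goes back to Yau's list \cite{Yau}: is every
closed form in a Pontrjagin class the Pontrjagin form of some metric?
This is the Riemannian counterpart of the Calabi conjecture. The same
question for the curvature form of a surface is solved by a conformal
change, but here conformal changes have no effect.

There are positive results for general connections on bundles of large
rank; see Datta \cite{Da1,Da2} and Pingali and Takhtajan \cite{PT}. In
that setting the rank supplies as many unknown functions as are needed.
For Levi-Civita connections the supply is fixed. A conformal structure
in dimension $n$ depends on $n(n+1)/2-1$ functions, whereas a closed
$4k$-form depends on $\binom{n-1}{4k-1}$ functions, and the sum of these
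numbers grows like $2^{n-3}$. So in high dimensions the problem is
heavily overdetermined.

Our main result, Theorem \ref{main}, is that the answer is nevertheless
affirmative if an arbitrarily small fraction of the second derivative of
the metric is given up. It holds on every closed manifold, in every
signature that the manifold admits, and in all degrees at once.
{\em Any closed forms representing the Pontrjagin classes are the
Pontrjagin forms of a single metric lying in $C^{1,\alpha}$ for all
$\alpha<1$.} There is no ambiguity in the Pontrjagin forms of such a
metric, since they are the limits of those of any smooth approximation
in these H\"older norms (Proposition \ref{extend}). For example, if
$p_1(M)$ vanishes in real cohomology then the first Pontrjagin form can
be made zero, whatever the higher classes are. There is also a
consequence for smooth metrics: with curvature bounded by $\Lambda$, one
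can match the given forms up to an exact error whose primitive is
smaller than any power of $1/\Lambda$ (Corollary \ref{smoothdata}).

Theorem \ref{sharp} shows that for $n\geq14$ the conclusion fails for
$C^{1,1}$ metrics. In these dimensions the threshold for the full
prescription problem is therefore exactly two derivatives. We do not
decide the problem for smooth metrics in low dimensions, nor for special
data such as the zero form, and we make no claim of optimality when only
the first Pontrjagin form is prescribed.

The proof is an iteration of the kind introduced by Nash and Kuiper
\cite{Nash,Kuiper}, with mollification as in \cite{CDS}. Oscillatory
errors are removed by integration by parts, as in \cite{DS}. All
exponents $\alpha<1$ were reached for isometric immersions by K\"all\'en
\cite{Kal}, and for the Monge--Amp\`ere system in \cite{Lew,CHIL}. Those
results use a large codimension to keep the various corrugations from
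interfering with one another. We must add exponentially many waves at
once, with no extra room. The new ingredient is a family of waves, one
closed chain of matrix entries for each component of the Chern--Simons
forms. All the leading interactions in the Pontrjagin forms, among these
waves and with those of earlier stages, vanish by a counting argument
(Lemma \ref{walk}). A strongly anisotropic choice of coordinates allows
the chains to be realised by perturbations of the metric (Section
\ref{local}). Waves from different charts do interfere, a difficulty
treated for isometric immersions in \cite{CSz}. In Section \ref{global}
we deal with it by moving the walls between the charts, so that each
point meets a wall at only a bounded number of stages.

\subsection{Basic constructions}
Throughout, $M$ is a closed manifold of dimension $n\geq3$, and $g_0$ is
a smooth metric on $M$ of any signature. All other metrics have the same
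signature. The letter $m$ always denotes an even integer with
$$
3\leq 2m-1\leq n .
$$
For a connection $\nd$ on $TM$ with curvature $F$ put
$s_m(\nd)=\Tr(F^m)$, where products of matrices of forms are exterior
products. As in \cite{BG}, the {\em Pontrjagin \IT{character} forms} of a
metric $g$ are
$$
\tau_k(g)=\frac{(-1)^k}{(2k)!\,(2\pi)^{2k}}\,s_{2k}(g),\qquad
s_m(g):=s_m(\nd^g).
$$
They represent the classes ${\rm ph}_k(TM)$. The classical forms
$p_k(g)$ and the $\tau_k(g)$ are polynomials in one another, by Newton's
identities.

The Chern--Simons transgression between two connections is
\begin{equation}\label{trans}
T_m(\nd+\gamma,\nd)=m\int_0^1\Tr\big(\gamma\,
(F+t\,d^\nd\gamma+t^2\gamma^2)^{m-1}\big)\,dt ,
\end{equation}
and $dT_m(\nd',\nd)=s_m(\nd')-s_m(\nd)$. We abbreviate
$T_m(\nd^g,\nd^{g_0})$ to $T_m(g)$, and write $\equiv$ for equality
modulo exact forms. For any smooth path of connections $\nd_t$, with
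curvatures $F_t$, the variation formula of \cite{CS} gives
\begin{equation}\label{path}
T_m(\nd_1,\nd_0)\equiv m\int_0^1\Tr\big(\partial_t\nd_t\,F_t^{m-1}\big)dt .
\end{equation}
In particular transgressions are additive modulo exact forms. Also
$T_m(U\nd U^{-1},\nd)\equiv0$ for any automorphism $U$ of $TM$ homotopic
to the identity, because along the corresponding path the integrand in
\eqref{path} is exact, by the Bianchi identity. Thus if $h$ is a small
symmetric $2$-tensor and we put
\begin{equation}\label{gauge}
U=1+\tfrac12g^{-1}h,\qquad
\sT_m(g,h)=T_m(U\nd^{g+h}U^{-1},\nd^g),
\end{equation}
then $\sT_m(g,h)$ depends locally on $g$ and $h$, and
\begin{equation}\label{add}
T_m(g+h)\equiv T_m(g)+\sT_m(g,h).
\end{equation}

For real $r\geq0$ we write $\|\cdot\|_r$ for the H\"older norm on $M$,
defined using a fixed finite atlas, and we set
$$
C^{1-}=\bigcap_{\alpha<1}C^{\alpha},\qquad
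C^{2-}=\bigcap_{\alpha<1}C^{1,\alpha}.
$$
Let $S_t$, $0<t\leq1$, be smoothing operators on tensor fields, obtained
from a partition of unity and convolution at scale $t$ in charts. For
$0<\alpha<1$ and integers $j\geq0$ they satisfy
\begin{equation}\label{moll}
\|S_tu\|_0\leq C\|u\|_0,\qquad
\|S_tu\|_{j+1}+\|\partial_tS_tu\|_j\leq Ct^{\alpha-1-j}\|u\|_\alpha .
\end{equation}

\section{Pontrjagin forms of H\"older metrics}

Like Jacobian determinants \cite{BN,Zust} and the Pfaffian \cite{BO},
the forms $s_m$ extend by continuity to data for which the pointwise
formula has no meaning. We include the short argument.

\begin{proposition}\label{extend}
Let $1-1/m<\alpha<1$ and $0\leq\beta<1-m(1-\alpha)$. There is a locally
Lipschitz map $\cT_m$ from $C^{1,\alpha}$ metrics to $C^\beta$ forms of
degree $2m-1$, given by a formula independent of $\alpha$ and $\beta$,
such that $\cT_m(g)\equiv T_m(g)$ for smooth $g$.
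\end{proposition}

\pf Put $\Gamma=\nd^g-\nd^{g_0}\in C^\alpha$ and
$\nd_t=\nd^{g_0}+S_t\Gamma$, and define
$$
\cT_m(g)=T_m(\nd_1,\nd^{g_0})
-m\int_0^1\Tr\big(\partial_tS_t\Gamma\;F_t^{m-1}\big)\,dt .
$$
By \eqref{moll} the integrand is $O(t^{m(\alpha-1)})$ in $C^0$ and
$O(t^{m(\alpha-1)-1})$ in $C^1$. So it is $O(t^{m(\alpha-1)-\beta})$ in
$C^\beta$, and this is integrable. The same estimate shows that $\cT_m$
is a finite sum of bounded multilinear expressions in $\Gamma$, so it is
locally Lipschitz. For smooth $g$, apply \eqref{path} on $[t_0,1]$ and
let $t_0\to0$.\epf

\noindent{\bf Definition:} For a $C^{1,\alpha}$ metric with
$\alpha>1-1/m$, we let $s_m(g)$ be the current $s_m(g_0)+d\cT_m(g)$. This
defines $\tau_k(g)$ when $m=2k$.
\vspace{0.2cm}

By the proposition, $s_m(g)$ is the limit of $s_m(g_j)$ whenever smooth
metrics $g_j$ tend to $g$ in $C^{1,\alpha'}$ for some $\alpha'>1-1/m$.
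Such sequences exist for $\alpha'<\alpha$. Hence $s_m(g)$ is independent
of all choices, and is unchanged by $C^{1,\alpha}$ conformal rescalings.
If $g$ also lies in $W^{2,m}$, then the curvatures of $S_tg$ converge in
$L^m$, so $s_m(g)$ is the integrable form given by the usual formula.
The proposition and the definition apply in the same way to any
invariant polynomial of degree $m$, and so to the $p_k$.

For $g\in C^{2-}$ all the $\cT_m(g)$ are defined and lie in $C^{1-}$.
Our main theorem says that, modulo exact forms, they are subject to no
other restriction.

\begin{theorem}\label{main}
For each $m$ let $\eta_m$ be a $(2m-1)$-form on $M$ of class $C^{1-}$.
Then there is a metric $g$ of class $C^{2-}$ such that, for every $m$,
the current $\cT_m(g)-\eta_m$ is exact. In particular
$$
s_m(g)=s_m(g_0)+d\eta_m\qquad\mbox{for every }m .
$$
Given $\beta<1/2$, the metric $g$ may be taken arbitrarily close to
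$g_0$ in $C^{1,\beta}$.
\end{theorem}

The proof occupies Sections \ref{norm}--\ref{global}. For smooth data we
obtain the following.

\begin{corollary}\label{smoothdata}
For $1\leq k\leq n/4$ let $\Omega_k$ be any smooth closed form
representing ${\rm ph}_k(TM)$.\\
\IT{i} There is a $C^{2-}$ metric $g$, with any prescribed smooth volume
density, such that $\tau_k(g)=\Omega_k$ for all $k$.\\
\IT{ii} For each $N$ and all sufficiently large $\Lambda$ there is a
smooth metric $g_\Lambda$, with curvature tensor of $C^0$ norm at most
$\Lambda$, such that $\tau_k(g_\Lambda)=\Omega_k+d\zeta_k$ and
$\|\zeta_k\|_0\leq\Lambda^{-N}$ for all $k$. These metrics tend to $g$ in
$C^1$.\\
\IT{iii} Statement \IT{i} also holds for the classical forms $p_k$ and
any smooth closed forms in the classes $p_k(TM)$.
\end{corollary}

\pf Part \IT{i} follows from the theorem and conformal invariance.

For \IT{ii} put $g_t=S_tg$. Then $\|g_t\|_2=O(t^{-\epsilon})$ for every
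$\epsilon>0$. Fix $\alpha<1$ exceeding all the numbers $1-1/m$, and put
$c=(1-\alpha)/2$. Since $\|g_t-g\|_{1+\alpha}=O(t^c)$, Proposition
\ref{extend} gives $\tau_k(g_t)=\Omega_k+d\zeta_{k,t}$ with
$\|\zeta_{k,t}\|_0=O(t^c)$. Now take $t=\Lambda^{-(N+1)/c}$.

For \IT{iii}, define the $\Omega_k$ from the given forms by Newton's
identities and apply \IT{i}. Replacing one factor at a time, we see that
any product of the $\tau_k(g_t)$ differs from the same product of the
$\Omega_k$ by the exterior derivative of a form of size $O(t^{c/2})$.
So $p_k(g)=\lim p_k(g_t)$ is the given form.\epf

\section{An obstruction at two derivatives}

Once the curvature is defined pointwise, the Pontrjagin forms satisfy
algebraic relations.

\begin{theorem}\label{sharp}
Let $n\geq14$. Among the pairs $(\Omega_1,\Omega_2)$ of smooth closed
forms representing ${\rm ph}_1(TM)$ and ${\rm ph}_2(TM)$, there is a
$C^\infty$ open and dense set for which the equations
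$\tau_1(g)=\Omega_1$, $\tau_2(g)=\Omega_2$ have no solution in
$C^{2-}\cap W^{2,4}$, and so none in $C^{1,1}$.
\end{theorem}

\pf At a point, $\tau_1$ and $\tau_2$ are determined by the metric and
the Weyl tensor (\cite{Avez}, \cite[Proposition 2.4]{BG}). The pairs
consisting of an inner product on $\bbR^n$ and a Weyl tensor for it form
a semialgebraic set of dimension $n^2(n^2-1)/12$. Let
$\mathcal P\subset\Lambda^4(\bbR^n)^*\oplus\Lambda^8(\bbR^n)^*$ be the
closure of its image under $(\tau_1,\tau_2)$. Then $\mathcal P$ is
$GL(n)$-invariant and semialgebraic, of at most this dimension. Now
$$
\binom n4+\binom n8>\frac{n^2(n^2-1)}{12}\qquad(n\geq14).
$$
For $n=14$ this reads $4004>3185$. For $n=15$ we have
$\binom n8=6435>4200$, and the ratio of $\binom n8$ to the right hand
side increases with $n$. So $\mathcal P$ is nowhere dense.

If $g$ is a solution then $(\Omega_1,\Omega_2)$ lies in $\mathcal P$
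almost everywhere, and hence everywhere. At a fixed point this fails for
an open and dense set of pairs, since exact forms take arbitrary values
there.\epf

\noindent{\bf Remark}: The same argument applies to a single form
$\tau_k$ whenever $\binom n{4k}>n^2(n^2-1)/12$. So for each $k\geq2$ the
exponent in Theorem \ref{main} is optimal for $\tau_k$ alone, once $n$ is
large.

\section{A weighted norm for curvature}\label{norm}

In this section and the next we work on $\bbR^n$, with coordinates
$x^0,\dots,x^{n-1}$, and $K\geq n$ is a parameter. It will be the ratio of
successive frequencies. In these two sections {\em $C$ denotes a constant
depending only on $n$}, while $C_K$ may also depend on $K$. The norm
$|\cdot|$ of a form or tensor is the largest absolute value of its
coordinate components.

Put $\kappa_0=K^{1/2}$ and $\kappa_a=1$ for $a\geq1$. For an $n\times n$
matrix $\gamma$ of forms let
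$$
|\gamma|_\kappa=\max_{a,b}\ |\gamma^a{}_b|/(\kappa_a\kappa_b).
$$
A $2$-form in position $(a,b)$ is {\em principal} if it lies in the ideal
generated by the $dx^i$ with $i\in\{a,b\}\setminus\{0\}$. Sorting the
monomials $dx^c\wedge dx^d$, we split any matrix of $2$-forms as
$F=F'+F''$, where $F'$ consists of the principal monomials and $F''$ of
the others. Define
$$
[F]=|F'|_\kappa+K|F''|_\kappa ,
$$
so that $|F|_\kappa\leq[F]\leq2K|F|_\kappa$.

The trace of a product of $m$ matrices is a sum over closed walks
$a_1,\dots,a_m,a_{m+1}=a_1$ in $\{0,\dots,n-1\}$. For such a walk let
$\rho$ be the number of $l\leq m$ with $a_l=0$, and let $D$ be the number
of distinct non-zero vertices. Then $D\leq m-\rho$, with equality exactly
when no non-zero vertex is repeated.

\begin{lemma}\label{walk}
\IT{i} A product of entries along a closed walk vanishes if more than $D$
of its factors are principal.\\
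\IT{ii} For matrices $F_l$ of $2$-forms and $\gamma$ of $1$-forms,
\begin{align*}
|\Tr(F_1F_2\cdots F_m)|&\leq C\,[F_1][F_2]\cdots[F_m],\\
|\Tr(\gamma F_2\cdots F_m)|&\leq CK\,|\gamma|_\kappa[F_2]\cdots[F_m].
\end{align*}
\end{lemma}

\pf All the principal factors lie in an ideal generated by $D$
one-forms, which gives \IT{i}. For \IT{ii} note that
$\prod_l\kappa_{a_l}\kappa_{a_{l+1}}=K^\rho$. So a product with $s$
factors taken from the matrices $F_l''$ is bounded by $CK^{\rho-s}$ times
the product of the norms. If it is non-zero, then \IT{i} gives
$m-s\leq m-\rho$ in the first trace, and $m-1-s\leq m-\rho$ in the
second.\epf

The extra factor $K$ in the second estimate is what we shall exploit. The
waves below attain it in every component of the transgression. They can
therefore correct an error at frequency $\mu$ by oscillating at frequency
$K\mu$, while the norm of the curvature grows by a factor independent
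of $K$.

\section{The local correction}\label{local}

Let $\mu\geq1$ and put
$$
\lambda=K\mu,\qquad w_a=K^{4a},\qquad
\bar g=\sum_a\varepsilon_aw_a^2\,(dx^a)^2,
$$
where the signs $\varepsilon_a$ give the signature. Endomorphisms of the
tangent bundle are written as matrices in the frame $w_a^{-1}\partial_a$.
In particular the curvature $R^g$ of a metric $g$ is a matrix of
$2$-forms. We write $\partial^j$ for any partial derivative of order $j$.

\begin{proposition}\label{stage}
There is a constant $C_*\geq n$ depending only on $n$, and for each
$K\geq n$ there are constants $\delta\in(0,1)$ and $C_K$, with the
following property. On an open set $V\subset\bbR^n$ let $g$ be a metric,
$e_m$ forms of degree $2m-1$, and $A$ a positive function, all smooth.
Suppose that
\begin{equation}\label{H1}
\begin{gathered}
|\partial^j(g-\bar g)|\leq\delta\mu^j\quad(0\leq j\leq n+3),\\
A\leq\delta\mu,\qquad|\partial^jA|\leq\delta\mu^jA\quad(1\leq j\leq n+3),
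\end{gathered}
\end{equation}
and
\begin{equation}\label{H2}
[\partial^jR^g]\leq A\mu^j\quad(j\leq n+1),\qquad
|\partial^je_m|\leq A^m\mu^{j-1}\quad(j\leq n).
\end{equation}
Let $V'$ be the set of points whose closed ball of radius $1/\mu$ lies
in $V$. Then on $V'$ there are a smooth symmetric $2$-tensor $h$ and
smooth forms $\zeta_m$ such that:\\
\IT{i} $|\partial^jh|\leq C_KA\lambda^{j-2}$ for $j\leq n+3$.\\
\IT{ii} The metric $g+h$ and the forms $e_m-\sT_m(g,h)+d\zeta_m$ satisfy
\eqref{H2} with $(C_*A,\lambda)$ in place of $(A,\mu)$.\\
\IT{iii} If $\chi$ is a smooth function with
$|\partial^j\chi|\leq\lambda^j$ for $0\leq j\leq n+3$, then \IT{ii} holds
for $\chi h$ and $\chi\zeta_m$, with $C_K$ in place of $C_*$.
\end{proposition}

\pf For a positive function $B$, we say that $f=O_\sigma(B)$ {\em to
order $J$} if
$$
|\partial^jf|\leq CB\,\mu^{\min(j,\sigma)}\lambda^{j-\min(j,\sigma)}
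\qquad(0\leq j\leq J).
$$
So the first $\sigma$ derivatives cost $\mu$ each, and later ones cost
$\lambda$. When no order is mentioned, $J=n$. Matrices of $1$-forms are
measured here by $|\cdot|_\kappa$, and matrices of $2$-forms by
$[\,\cdot\,]$. By the Leibniz rule and Lemma \ref{walk} these bounds may
be multiplied, keeping the least $\sigma$ and the least order. We take
$\delta$ small enough that each of the finitely many quantities
$C_K\delta$ below is at most $K^{-2}$. Write $R=R^g$.

\step1{The chains}
To each subset $I\subset\{0,\dots,n-1\}$ with $2m-1$ elements, for any
$m$, we attach a {\em chain of length $m$}. Let $i_1<\dots<i_{m-1}$ be
the $m-1$ smallest non-zero elements of $I$, let $v_1<\dots<v_m$ be the
remaining elements, and put $i_0=i_m=0$. For $l=1,\dots,m$, the $l$th
{\em edge} of the chain joins $i_{l-1}$ to $i_l$ and has {\em
polarisation} $v=v_l$. If $v\neq0$ we name its endpoints $a,b$ so that
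$a<b$; then $a<b<v$. If $v=0$, which can happen only for $l=1$, we put
$a=i_1$ and $b=0$.

Give the chains distinct positive integers $N_I\leq2^n$, and define the
phases of the chain $I$ by
$$
z^0=\mu x^0,\qquad z^i=N_I\lambda x^i\quad(i\geq1),\qquad
\phi_l=z^{i_l}-z^{i_{l-1}} .
$$
Note that $\phi_1+\dots+\phi_m=0$. Each chain also has an amplitude
$f_I$. These are chosen in Step 6, and will satisfy
\begin{equation}\label{amp}
f_I=O_{\sigma_m}(A)\ \mbox{ to order }n+3,\qquad
\sigma_m:=n+2-m\geq3 .
\end{equation}
For $l<m$ put
$$
\psi_l=\frac{A\sin\phi_l}{\lambda\,\partial_a\phi_l},\qquad
u_l=\frac A\lambda\cos\phi_l ,
$$
and for the last edge, where $a=0$, put
$$
\psi_m=\frac{f_I\cos\phi_m}{\lambda\mu},\qquad
u_m=\partial_0\psi_m=-\frac{f_I}\lambda\sin\phi_m
+\frac{\partial_0f_I}{\lambda\mu}\cos\phi_m .
$$
Let $E_{bc}$ be the $\bar g$-skew matrix with entries
$(E_{bc})^p{}_q=\varepsilon_p(\delta_{pb}\delta_{qc}-\delta_{pc}\delta_{qb})$.
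For each edge define
\begin{align*}
h_l&=2w_aw_b\kappa_a\kappa_b\,\psi_l\,(dx^b\otimes dx^v+dx^v\otimes dx^b),\\
\gamma_l&=\kappa_a\kappa_b\,u_l\,E_{ba}\,dx^v,
\end{align*}
except that $h_l$ is halved when $v=0$. Let $h$ and $\gamma$ be the sums
of these over all edges of all chains. Part \IT{i} is then clear.

\step2{The change in the connection}
With $U$ as in \eqref{gauge}, put
$\tilde\gamma=U\nd^{g+h}U^{-1}-\nd^g$. We claim that
\begin{equation}\label{conn}
\tilde\gamma=\gamma+O_0(K^{-2}A/\lambda)\qquad\mbox{to order }n+2 .
\end{equation}
In the linearised Christoffel symbols the term $\frac12g^{-1}dh$ is
cancelled by $-dU\,U^{-1}$. What remains, at $g=\bar g$, is
$$
L(h)^p{}_q=\frac{\varepsilon_p}{2w_pw_q}
\sum_c(\partial_qh_{pc}-\partial_ph_{qc})\,dx^c .
$$
The difference $\tilde\gamma-L(h)$ is a sum of terms of the types
$(g-\bar g)\,\partial h$, $h\,\partial h$ and $h\,\partial g$, whose
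coefficients are smooth functions of $g$ and $h$. By \eqref{H1} and
\IT{i} it is $O_0(C_K\delta A/\lambda)$ to order $n+2$. Next,
$$
L(h_l)=\kappa_a\kappa_b\sum_c\frac{w_a}{w_c}\,\partial_c\psi_l
\Big(E_{bc}\,dx^v+\frac{w_b}{w_v}E_{vc}\,dx^b\Big),
$$
halved when $v=0$, and each $\partial_c\psi_l$ is $O_0(KA/\lambda)$ to
order $n+2$.

Suppose $v\neq0$. The terms with $c>a$, and the second term with $c=a$,
carry a factor at most $K^{-4}$. They are therefore
$O_0(K^{-5/2}A/\lambda)$. The first term with $c=a$ is $\gamma_l$, apart
from a term containing $\partial_aA$ when $l<m$. Terms with $c<a$ occur
only for $1<l<m$. There $\phi_l$ does not depend on $x^c$, so the
derivative again falls on $A$.

Suppose $v=0$. The term $c=0$ vanishes because $E_{00}=0$. The term $c=a$
gives $\gamma_l$, and in everything else the derivative falls on $A$.

By \eqref{H1} all the terms containing a derivative of $A$ are
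$O_0(C_K\delta A/\lambda)$. This proves \eqref{conn}.

\step3{The modes}
Expanding the sines and cosines, write
$$
\gamma=\sum_\nu e^{\ii\lambda\xi_\nu\cdot x}\gamma_\nu,\qquad
d\gamma=\sum_\nu e^{\ii\lambda\xi_\nu\cdot x}\Phi_\nu,\qquad
\Phi_\nu=\ii\lambda\,\xi_\nu\wedge\gamma_\nu+d\gamma_\nu .
$$
There are two complex conjugate {\em modes} $\nu$ for each edge, and the
slow factors $e^{\pm\ii\mu x^0}$ are kept inside $\gamma_\nu$. So the
integer covector $\xi_\nu$ has $dx^i$-component $\pm N_I$ if $i$ is a
non-zero endpoint of the edge, and has no other components. In
particular {\em the entries of $\xi_\nu\wedge\gamma_\nu$ are principal}.
Also $|d\gamma_\nu|_\kappa\leq CA/K$. With derivatives included, for a
mode of a chain of length $m$ we get
\begin{equation}\label{modes}
\begin{aligned}
\gamma_\nu&=O_{\sigma_m-1}(A/\lambda)&&\mbox{to order }n+2,\\
\Phi_\nu&=O_{\sigma_m-2}(A)&&\mbox{to order }n+1 .
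\end{aligned}
\end{equation}

By \eqref{conn}, the curvature of $\nd^g+t\tilde\gamma$, for
$0\leq t\leq1$, is
$$
R_t=R+t\,d\gamma+O_0(A/K)\qquad\mbox{to order }n+1 .
$$
Here we use that $\tilde\gamma^2$, and the products of $\tilde\gamma$
with the connection matrix of $g$, are $O_0(C_K\delta A)$ by \eqref{H1}.
Moreover $R^{g+h}=U^{-1}R_1U$ differs from $R_1$ by $O_0(C_K\delta A)$.
Hence $R^{g+h}=O_0(A)$ to order $n+1$, which is the curvature estimate
in \IT{ii}.

By \eqref{trans} and Lemma \ref{walk} we also have
$$
\sT_m(g,h)=m\int_0^1\Tr\big(\gamma\,(R+t\,d\gamma)^{m-1}\big)dt
+O_0(A^m/\lambda).
$$
The integral is a linear combination, with universal coefficients, of
terms
$$
Z=e^{\ii\lambda\Xi\cdot x}\,Y,\qquad
Y=\Tr(\gamma_\nu\Psi_2\cdots\Psi_m).
$$
Each $\Psi_l$ is either $R$ or some $\Phi_{\nu'}$, and $\Xi$ is the sum of
the covectors $\xi$ of all the modes that occur, with multiplicity. By
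\eqref{modes} and Lemma \ref{walk}, $Y=O_1(A^m/\mu)$ to order $n+1$.

\step4{The terms with $\Xi\neq0$}
Choose a constant vector $X$ with $\Xi(X)=1$ and $|X|\leq1$, in such a way
that $-X$ is chosen for $-\Xi$. Cartan's formula for the Lie derivative
of $Z$ along $X$ gives
$$
\ii\lambda Z=d\iota_XZ+\iota_XdZ-e^{\ii\lambda\Xi\cdot x}\partial_XY .
$$
The last term is $O_0(A^m)$. Since each
$e^{\ii\lambda\xi_{\nu'}\cdot x}\Phi_{\nu'}$ is closed,
$e^{-\ii\lambda\Xi\cdot x}dZ$ is the sum of
$\Tr(\Phi_\nu\Psi_2\cdots\Psi_m)$ and of terms
$\pm dx^c\wedge\Tr(\gamma_\nu\cdots\partial_cR\cdots)$. By the two
estimates of Lemma \ref{walk}, respectively, these are also $O_0(A^m)$.
Thus $Z$ is the exterior derivative of $\iota_XZ/(\ii\lambda)$, up to
$O_0(A^m/\lambda)$. Summing, we obtain a real form $\zeta_m$, which is
$O_0(KA^m/\lambda^2)$ to order $n+1$, such that
\begin{equation}\label{osc}
\sT_m(g,h)=\Sigma_m+d\zeta_m+O_0(A^m/\lambda).
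\end{equation}
Here $\Sigma_m$ is the contribution of the terms with $\Xi=0$.

\step5{The terms with $\Xi=0$}
Let $\Sigma_m^<$ be the part of $\Sigma_m$ that involves only chains of
length less than $m$. It is real, and $\Sigma_2^<=0$. We claim that
\begin{equation}\label{res}
\Sigma_m=\Sigma_m^<+\frac{A^{m-1}}\mu\sum_{|I|=2m-1}c_If_I\,dx^I
+O_0(A^m/\lambda),
\end{equation}
where $c_I=\pm m\,2^{2-m}N_I^{m-1}$.

Expand each trace over closed walks. Split each $R$ as $R'+R''$, and each
$\Phi_\nu$ into its two displayed summands. The entries of $R'$ and of
$\lambda\xi_\nu\wedge\gamma_\nu$ are principal; call those of $R''$ and
$d\gamma_\nu$ {\em small}. A product with $s$ small factors is
$O_0(K^{\rho-s}A^m/\lambda)$. By Lemma \ref{walk} it vanishes unless
$m-1-s\leq D\leq m-\rho$. So it can be absorbed in the error unless
$$
s=\rho-1\qquad\mbox{and}\qquad D=m-\rho .
$$

Consider a non-zero product of this kind that contains a mode of a chain
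$I$. Let $i$ be a non-zero endpoint of the corresponding edge. The walk
visits $i$ only once, so exactly two factors meet $i$. No other factor
contributes to the $dx^i$-component of $\Xi$. Since $\Xi=0$ and the $N_I$
are distinct, the second factor at $i$ is also a mode of $I$. It cannot
belong to the same edge, for then both factors would be multiples of the
same $dx^v$. So it belongs to the other edge of $I$ at $i$. Continuing in
both directions, we find that every edge of $I$ occurs in the product.
Hence $I$ has length at most $m$. If its length is $m$, then the product
consists of the edges of $I$, each once, and $\rho=1$, $s=0$.

It remains to add up these last products, for a fixed chain $I$ of length
$m$. Regard $z^{i_1},\dots,z^{i_{m-1}}$ as coordinates on a torus, with
$A$, $f_I$, $\partial_0f_I$ and $z^0$ frozen. Let $d'$ be the exterior
derivative in these variables, and let $\langle\cdot\rangle$ denote the
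average of the coefficients over the torus. Since
$m\int_0^1t^{m-1}dt=1$, the required sum is the part of
$\langle\Tr(\gamma\,(d'\gamma)^{m-1})\rangle$ that contains each edge of
$I$ once. The walk may begin with any edge and run round the chain in
either direction. The two directions give the same sign, because the
$E_{ba}$ are skew and $m$ is even. With $\theta_l=u_l\,dx^{v_l}$, the sum
is therefore
$$
\pm2K\sum_{l=1}^m\Big\langle\theta_l\wedge\prod_{l'\neq l}d'\theta_{l'}
\Big\rangle
=\pm2mK\Big\langle\theta_m\wedge\prod_{l<m}d'\theta_l\Big\rangle ,
$$
the equality being integration by parts on the torus. We have
$$
dx^{v_m}\wedge\prod_{l<m}d'\theta_l
=\pm(N_IA)^{m-1}\sin\phi_1\cdots\sin\phi_{m-1}\;dx^I .
$$
The phases $\phi_1,\dots,\phi_{m-1}$ are also coordinates on the torus,
and $\phi_m$ is minus their sum. Since $m$ is even,
$$
\langle\sin\phi_1\cdots\sin\phi_{m-1}\sin\phi_m\rangle=\pm2^{1-m},\qquad
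\langle\sin\phi_1\cdots\sin\phi_{m-1}\cos\phi_m\rangle=0 .
$$
So the term of $u_m$ containing $\partial_0f_I$ drops out. As
$K/\lambda=1/\mu$, we obtain \eqref{res}.

\step6{The amplitudes}
We choose the $f_I$ by induction on the length. Suppose that \eqref{amp}
holds for the chains of length less than $m$. Since
$\sigma_{m-2}-2=\sigma_m$, it follows from \eqref{modes} and Lemma
\ref{walk} that $\Sigma_m^<=O_{\sigma_m}(A^m/\mu)$. By \eqref{H2} the
same bound holds for $e_m$. So the functions $\hat f_I$ defined by
$$
e_m-\Sigma_m^<=\frac{A^{m-1}}\mu\sum_{|I|=2m-1}c_I\hat f_I\,dx^I
$$
are $O_{\sigma_m}(A)$ to order $n$. Let $f_I$ be the convolution of
$\hat f_I$ with a standard mollifier of radius $1/\lambda$. By \eqref{H1},
$A$ varies by a bounded factor on balls of this radius. Putting the
derivatives beyond the $n$th on the mollifier, we get \eqref{amp}. Since
the first derivative of $\hat f_I$ costs only $\mu$, we also have
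$f_I-\hat f_I=O_0(A/K)$. There are fewer than $n$ lengths, so all the
constants depend only on $n$. For the same reason the domain shrinks by
less than $n/\lambda\leq1/\mu$ in total.

Now \eqref{osc} and \eqref{res} give
$e_m-\sT_m(g,h)+d\zeta_m=O_0(A^m/\lambda)$, and \IT{ii} is proved.

For \IT{iii} no cancellation is needed. The tensor $\chi h$ satisfies
\IT{i}. As in Steps 2 and 3, the corresponding $\tilde\gamma$ is
$O_0(C_KA/\lambda)$ to order $n+2$, and the curvatures $R_t$ and
$R^{g+\chi h}$ are $O_0(C_KA)$ to order $n+1$. So each of $e_m$,
$\sT_m(g,\chi h)$ and $d(\chi\zeta_m)$ is $O_0(C_KA^m/\lambda)$.\epf

\section{Iteration on a closed manifold}\label{global}

We return to $M$ and fix the forms $\eta_m$ of Theorem \ref{main}. Put
$\eta_m^\mu=S_{1/\mu}\eta_m$.
\vspace{0.2cm}

\noindent{\bf Definition:} Let $A,\mu\geq1$ be constants. An {\em
approximate solution of size $(A,\mu)$} consists of a smooth metric $g$
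and smooth forms $e_m$ such that $T_m(g)+e_m\equiv\eta_m^\mu$ for all
$m$, and
$$
\|g\|_{j+2}\leq A\mu^j\quad(0\leq j\leq n+1),\qquad
\|e_m\|_j\leq A^m\mu^{j-1}\quad(0\leq j\leq n).
$$

\begin{proposition}\label{run}
Let $0<\epsilon\leq1/6$, put $K=(2C_*)^{1/\epsilon}$, and let $\hat g$ be
a continuous metric on $M$. There are constants $\delta_0>0$ and
$\Lambda,\mu_*\geq1$ with the following property. Let $(g,e_m)$ be an
approximate solution of size $(A,\mu)$, where
$$
\|g-\hat g\|_0\leq\delta_0,\qquad\mu\geq\mu_*,\qquad
\mu^\epsilon\leq A\leq\mu^{2/3},
$$
and put $\mu_q=K^q\mu$. Then $(g,e_m)$ is the initial term of a sequence
of approximate solutions $(g^{(q)},e_m^{(q)})$, $q\geq0$, of sizes
$(\Lambda K^{q\epsilon}A,\mu_q)$, with
\begin{equation}\label{incr}
\|g^{(q+1)}-g^{(q)}\|_j\leq\Lambda K^{q\epsilon}A\,\mu_q^{j-2}
\qquad(0\leq j\leq n+3).
\end{equation}
The $g^{(q)}$ converge in $C^1$ to a metric.
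\end{proposition}

\pf Let $\delta$ be as in Proposition \ref{stage}. About any point there
are coordinates in which $\hat g$ equals $\bar g$ at that point. So we can
choose charts, numbered $\nu=1,\dots,J$, and smooth functions $\rho_\nu$
on $M$, with these properties: the sets $\{\rho_\nu<0\}$ cover $M$, and
$\{\rho_\nu\leq1\}$ is a compact subset of the $\nu$th chart on which
$|\hat g-\bar g|\leq\delta/3$. Choose $\delta_0$ so that
$\|g-\hat g\|_0\leq\delta_0$ implies $|g-\hat g|\leq\delta/3$ on these
sets. In this proof $C$ may depend on $K$, the charts, the $\rho_\nu$ and
the $\eta_m$. We shall choose a large constant $L$ depending on the same
data, then $\Lambda$, and finally $\mu_*$.

\step1{Walls and weights}
At stage $q$ put $t_\nu=2^q\rho_\nu$. The {\em active chart} at a point is
the least $\nu$ for which $t_\nu\leq1$ there. A point is {\em near a wall}
if some $t_\nu$ lies in $[1/8,8]$. A point that is not near a wall has
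the same active chart at stages $q$ and $q+1$.

Fix a smooth function $\chi:\bbR\to[0,1]$ that vanishes on $[1/2,2]$ and
equals $1$ outside $(1/4,4)$. Fix also a smooth non-decreasing function
$\varphi:\bbR\to[0,9]$ that vanishes for $t\leq1/16$, equals $4+\log_2t$
on $[1/8,16]$, and is constant for $t\geq32$. Put
$$
\chi_q=\prod_\nu\chi(2^q\rho_\nu),\qquad
A_q=LK^{q\epsilon}A\prod_\nu L^{\varphi(2^q\rho_\nu)} .
$$
Since $K^\epsilon=2C_*$, the functions $A_q$ satisfy
\begin{equation}\label{growth}
A_{q+1}\geq2C_*A_q\ \mbox{ everywhere},\qquad
A_{q+1}\geq LA_q\ \mbox{ near a wall}.
\end{equation}
On the other hand $\varphi$ is bounded, so the losses at the walls do not
accumulate:
\begin{equation}\label{bounded}
\mu_q^\epsilon\leq A_q\leq L^{9J+1}K^{q\epsilon}A\leq L^{9J+1}\mu_q^{2/3}.
\end{equation}

\step2{The inductive hypothesis}
We construct the sequence so that
$T_m(g^{(q)})+e_m^{(q)}\equiv\eta_m^{\mu_q}$ and:
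\begin{itemize}
\item[(a)] at each point, in its active chart, $g^{(q)}$ and $e_m^{(q)}$
satisfy \eqref{H2} with $(A_q,\mu_q)$ in place of $(A,\mu)$;
\item[(b)] $\|g^{(p+1)}-g^{(p)}\|_j\leq C\mu_p^{j-2}\sup A_p$ for $p<q$
and $j\leq n+3$.
\end{itemize}
By interpolation, the $C^j$ norm of the curvature of $g$ is at most
$C\|g\|_{j+2}$. So (a) holds at $q=0$ if $L$ is large.

Suppose that (a) and (b) hold at stage $q$. By \eqref{bounded}, and by
summing a geometric series, they imply the stated size at stage $q$, and
\eqref{incr} at the earlier stages. The constant $\Lambda$ so obtained is
independent of $q$, $A$ and $\mu$. In particular
\begin{equation}\label{close}
\|g^{(q)}-g\|_0\leq2\Lambda\mu^{-4/3},\qquad
\|g^{(q)}\|_j\leq\Lambda\mu_q^{j-1/3}\quad(1\leq j\leq n+3).
\end{equation}
The $j$th derivatives of $\chi_q$ and of $\log A_q$, for
$1\leq j\leq n+3$, are at most $2^{qj}$ times a constant depending on
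$L$, while $\mu_q\geq2^q\mu_*$. So for large $\mu_*$ the hypotheses
\eqref{H1} hold for $(g^{(q)},A_q,\mu_q)$ on each set
$\{\rho_\nu\leq1\}$, and $\chi_q$ satisfies the condition in Proposition
\ref{stage} \IT{iii}.

\step3{The next stage}
The open sets
$$
V_\nu=\{t_\nu<1,\ t_{\nu'}>1\mbox{ for all }\nu'<\nu\}
$$
are disjoint and cover the support of $\chi_q$, and the chart $\nu$ is
active on $V_\nu$. At a point of this support in $V_\nu$ we have
$t_\nu\leq1/2$, and $t_{\nu'}\geq2$ for $\nu'<\nu$. So $V_\nu$ contains
the coordinate ball of radius $2^{-q}/C$ about the point, and for large
$\mu_*$ the point lies in $V_\nu'$.

Apply Proposition \ref{stage} on each $V_\nu$. Multiplying the results by
$\chi_q$ gives a smooth tensor $h$ and smooth forms $\zeta_m$ on all of
$M$. Put
$$
g^{(q+1)}=g^{(q)}+h,\qquad
e_m^{(q+1)}=e_m^{(q)}-\sT_m(g^{(q)},h)+d\zeta_m
+\eta_m^{\mu_{q+1}}-\eta_m^{\mu_q}.
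$$
The required congruence follows from \eqref{add}, and (b) follows from
part \IT{i} of Proposition \ref{stage}.

To check (a), note first that by \eqref{moll}, with $\alpha=1-\epsilon$,
$$
\|\eta_m^{\mu_{q+1}}-\eta_m^{\mu_q}\|_j\leq C\mu_q^{j-1+\epsilon}.
$$
Since $A_q^m\geq\mu_q^{2\epsilon}$, this contributes at most
$A_q^m\mu_{q+1}^{j-1}$ in any of the charts, if $\mu_*$ is large.

At a point not near a wall, $\chi_q=1$ in a neighbourhood and the active
chart does not change. Part \IT{ii} of Proposition \ref{stage} gives
\eqref{H2} with $(2C_*A_q,\mu_{q+1})$, and this suffices by
\eqref{growth}.

At a point near a wall, either part \IT{iii} applies, or $h$ and the
$\zeta_m$ vanish in a neighbourhood. In both cases \eqref{H2} holds with
$(CA_q,\mu_{q+1})$ in the old active chart. The quantities estimated are
tensors, so it also holds in the new active chart, with a larger $C$.
This $C$ does not depend on $L$. Taking $L\geq C$, we get (a) from
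\eqref{growth}, and the induction is complete.

Finally, \eqref{incr} gives convergence in $C^1$, and the limit is
non-degenerate because it is within $\delta$ of $\bar g$ in the
charts.\epf

\noindent{\bf Proof of Theorem \ref{main}:}
We apply Proposition \ref{run} repeatedly, with $\epsilon_i=1/(6i)$ in the
$i$th run. For a suitable constant $C$ and all large $\mu$, the pair
$(g_0,\eta_m^\mu)$ is an approximate solution of size $(C\mu^{1/2},\mu)$.
Start the first run from it, with $\hat g=g_0$.

Suppose that the $i$th run has been constructed. Let $\hat g$ be its
limit, and let $\delta_0,\Lambda,\mu_*$ be the constants belonging to
$\epsilon_{i+1}$ and $\hat g$. Along the $i$th run the first component of
the size is a fixed multiple of $\mu_q^{\epsilon_i}$. So for some large
$q\geq1$ the $q$th term is within $\delta_0$ of $\hat g$, has size
$(\mu_q^{2\epsilon_i},\mu_q)$, and satisfies $\mu_q\geq\mu_*$ and
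$\mu_q^{\epsilon_i}\geq\Lambda$. Discard the later terms, and start run
$i+1$ from this one. At any frequency $\mu'$ of the new run, the quantity
$\Lambda K^{q\epsilon}A$ in Proposition \ref{run} is at most
$(\mu')^{3\epsilon_i}$.

Joining the runs, we get approximate solutions $(g^{(p)},e_m^{(p)})$ of
sizes $(B_p,\mu_p)$, with $\mu_0=\mu$ and
$$
\mu_{p+1}\geq2\mu_p,\qquad B_p\leq C\mu_p^{1/2},\qquad
\frac{\log B_p}{\log\mu_p}\to0 .
$$
By \eqref{incr} and interpolation,
$$
\|g^{(p+1)}-g^{(p)}\|_{1+\alpha}\leq CB_p\,\mu_p^{\alpha-1}
\qquad(0\leq\alpha<1).
$$
Here $C$ is independent of $p$ and $\mu$. So the $g^{(p)}$ converge in
every $C^{1,\alpha}$ to a limit $g$. For $\beta<1/2$ we have
$\|g-g_0\|_{1+\beta}\leq C_\beta\,\mu^{\beta-1/2}$. For large $\mu$,
therefore, $g$ is a metric as close to $g_0$ as we wish.

The forms $\cT_m(g^{(p)})+e_m^{(p)}-\eta_m^{\mu_p}$ are exact, and
$\|e_m^{(p)}\|_0\leq B_p^m/\mu_p\to0$. By Proposition \ref{extend} they
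converge uniformly to $\cT_m(g)-\eta_m$. On a closed manifold a limit of
exact currents is exact, and the theorem follows.\epf

\end{document}
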